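\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\KI}{K\tilde\times I}

\title{\large\bfseries POLYNOMIAL BOUNDS FOR TRIANGULATIONS\\ OF SEIFERT FIBRED MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the number of Pachner moves needed to connect two triangulations of a Seifert fibred 3-manifold is bounded by a universal polynomial in their numbers of tetrahedra, unless every fibration of the manifold has base $S^2$ and three singular fibres. The result includes the 3-sphere. The earlier bounds were exponential for the 3-sphere and towers of exponentials for Haken Seifert fibred spaces.
\end{abstract}

\section{INTRODUCTION}

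The boundary of a 4-simplex consists of five tetrahedra. If some of them form a ball in a triangulated 3-manifold, we may replace that ball by the one formed by the others. This is a \emph{Pachner move}. Triangulations need not be combinatorial, and the ball may have identifications on its boundary. If the manifold has boundary, gluing on or shelling off a tetrahedron also counts as a move. Pachner \cite{Pa} showed that finitely many moves connect any two triangulations of a compact 3-manifold. We ask how many.

For Seifert fibred spaces with boundary or with an essential vertical torus, Mijatovi\'c \cite{Mi2} gave the bound $e^6(10p)+e^6(10q)$. Here $p$ and $q$ count tetrahedra and $e^6$ is a tower of six exponentials. He remarked that its height can be lowered to three. For the 3-sphere the best known bound is $2^{O(t^2)}$, due to Mijatovi\'c \cite{Mi1} and King \cite{Ki}, and Lackenby \cite{La3} has recently raised the possibility of a polynomial one. We prove the following.

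\begin{thm}\label{thm:intro}
There is a polynomial $\Pi$ with the following property. Let $M$ be the 3-sphere, or a compact orientable Seifert fibred space which has non-empty boundary or contains an essential vertical torus. Then any two triangulations of $M$, with $p$ and $q$ tetrahedra, become isomorphic after at most $\Pi(p+q)$ Pachner moves.
\end{thm}

The polynomial does not depend on $M$. Theorem~\ref{thm:main} adds lens spaces and prism manifolds and controls the isomorphism on the boundary. A move changes the number of tetrahedra by at most three, so only the degree of the bound can be improved. We have not computed that degree.

The towers in \cite{Mi2} arise because normal surfaces of exponential weight are built into the triangulation one disc at a time. Our main tool, theorem~\ref{thm:U}, builds in such a surface at a cost polynomial in the \emph{logarithm} of its weight.

The closest results in spirit are Lackenby's polynomial bounds on Reidemeister moves \cite{La1,La2}, which rely on arc presentations in $S^3$. Our method is different, but it has several ancestors. Section~\ref{ss:trees} combines the tree--cotree decomposition with ideas from Haken's lemma, orbit counting \cite{AHT} and independent generators \cite{Ga}. Section~\ref{ss:spirals} is analogous to the bound on periodicity for quadratic word equations \cite{DR} and to the search for torus summands in \cite{La1}. Section~\ref{ss:trace} is a Lempel--Ziv parse of a curve, related to \cite{EN,Mo}. Section~\ref{sec:sphere} adapts the crushing of normal spheres \cite{JR,Bu}. The outline of section~\ref{sec:bundles} follows \cite{Mi2}, with an essential input from Jackson \cite{Ja}.

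\section{SOME NORMAL SURFACE THEORY AND SOME SCAFFOLDING}

All 3-manifolds are compact, connected and orientable, and triangulations are considered up to isotopy. Every statement below has a size parameter $n$, which is the total number of cells in its data unless we say otherwise. A quantity is \emph{small} if it is bounded by a polynomial in $n$ that depends on nothing else. Two triangulations are \emph{close} if a small number of Pachner moves connects them. We shall add up small numbers of such bounds, but we compose only a bounded number of them. We write $\KI$ for the orientable $I$-bundle over the Klein bottle.

We start with the known results that we need.

\begin{prop}\label{prop:known}
Let $M$ be triangulated with $t$ tetrahedra.
\begin{enumerate}
\item[(a)] Fundamental and vertex surfaces have weight $2^{O(t)}$, also when one octagon type is allowed \cite{HLP}.
\item[(b)] A solid torus has a meridian disc which is a vertex surface. A closed reducible manifold has such an essential sphere, and a closed irreducible toroidal manifold has such an essential torus \cite{JT}.
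\item[(c)] Let $M$ be closed and irreducible, and let $F$ be a connected incompressible normal surface of least weight in its isotopy class. If $F=F_1+F_2$ in reduced form, then no component of $F_1$ or $F_2$ has positive Euler characteristic \cite[theorem 4.1.36]{Ma}.
\item[(d)] A one-vertex triangulation of $S^3$ contains a normal sphere with a quadrilateral or an almost normal sphere with one octagon (Rubinstein and Thompson; see \cite{Th,JR}).
\item[(e)] A Seifert fibred space with boundary, other than a solid torus, contains disjoint normal essential annuli of total weight $2^{O(t^2)}$ which cut it into solid tori \cite{Ja}.
\item[(f)] If $M$ is a lens space other than $\RP^3$ or a prism manifold, the 86th barycentric subdivision contains the core of a Heegaard solid torus \cite{LS}.
\end{enumerate}
\end{prop}

\begin{prop}[\cite{MSTW}]\label{prop:mstw}
Given two systems of $m$ disjoint arcs in a compact surface, some homeomorphism fixed on the boundary makes them cross $O(m^4)$ times.
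\end{prop}

Removing discs around the vertices shows that two small cell structures on a surface have a small union after such a homeomorphism. We also use the relative form of Pachner's theorem: triangulations that agree on the boundary are connected by interior moves (see \cite{TV,Li}). So a modification from a fixed finite list of pictures costs a bounded number of moves.

Finally we recall the classification of Seifert fibrations \cite{Wa}. The fibration of a manifold with boundary is unique up to isotopy, except for the solid torus, $T^2\times I$ and $\KI$. A closed manifold with an essential vertical torus has one fibration up to homeomorphism, except for one flat manifold which has two.

\medskip
\noindent\textbf{Definition.} A \emph{scaffold} in $M$ is a 2-dimensional cell complex $Z\supset\partial M$ which cuts $M$ into balls, its \emph{rooms}. We identify it with the triangulation obtained by subdividing $Z$ barycentrically twice and coning off the rooms.

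A graph in a closed surface $\Sigma$ is \emph{cellular} if its faces are discs. Cellular graphs $G_1,\dots,G_k$ define a scaffold in $\Sigma\times[0,k]$, called a \emph{stack}. It consists of the slices $\Sigma\times\{i\}$ and the walls $G_i\times[i-1,i]$, which form its \emph{layers}. Each slice carries the union of the graphs that meet it.

\begin{lem}\label{lem:moves}
The following operations and their inverses cost a small number of Pachner moves, provided that all the cell complexes involved, and their unions on each slice, are small.
\begin{enumerate}
\item[(a)] Passing from a triangulation to the scaffold given by its 2-skeleton.
\item[(b)] Subdividing a scaffold.
\item[(c)] Adding a disc which is properly embedded in a room.
\item[(d)] Adding to a room the cone on a connected graph in its boundary, inserting a layer along a surface in the scaffold, or enlarging the graph of a layer.
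\end{enumerate}
\end{lem}

\begin{proof}
Parts (a), (b) and (c) are the constructions of \cite[sections 4 and 5]{Mi1} and \cite[section 4]{Mi2}. An edge can be subdivided by a number of moves linear in its degree. Two triangulations of a 2-cell with the same boundary are related by linearly many 2-dimensional moves. Each of these takes at most two 3-dimensional moves, since the adjacent rooms are cones. In (c) the union of the two new cones is shellable, so it turns into a single cone in linearly many moves.

For (d), note that a simplicial disc can be built from its boundary by adding arcs, each of which divides a face in two. So two nested cellular graphs have a common refinement that can be reached from either by such arcs. The cone or product on each arc is a disc as in (c). Likewise a collar of a surface can be cut off by discs, one handle of the surface at a time.
\end{proof}

In particular, a layer can be inserted into a stack, deleted or replaced whenever the graphs involved and their neighbours have a small union.

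\section{THE MAIN THEOREM}

A closed Seifert fibred space has an essential vertical torus unless it has base $S^2$ and at most three singular fibres, or base $\RP^2$ and at most one. Two or fewer singular fibres over $S^2$ give $S^3$, $S^2\times S^1$ and the lens spaces. The fibrations over $\RP^2$ add the prism manifolds and $\RP^3\#\RP^3$. All of these are covered below.

\begin{thm}\label{thm:main}
There is a polynomial $\Pi$ with the following property. Let $M$ be a compact orientable 3-manifold which admits a Seifert fibration other than one over $S^2$ with exactly three singular fibres. Let $Y$ be a possibly empty union of components of $\partial M$. Let $P$ and $Q$ be triangulations of $M$, with $p$ and $q$ tetrahedra, which induce isotopic triangulations of $Y$. Then at most $\Pi(p+q)$ Pachner moves transform $P$ into a triangulation isomorphic to $Q$. The isomorphism is realized by a homeomorphism which preserves each component of $\partial M$ and is isotopic to the identity on $Y$.
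\end{thm}

When the fibration is unique up to isotopy, this homeomorphism can be isotoped to preserve fibres, as in \cite{Mi2}. The moves form a certificate, so homeomorphism with a triangulated manifold in this class can be certified in polynomial time.

We do not prove the theorem for the remaining manifolds with three singular fibres over $S^2$, which \cite{Mi2} also excludes. Our proof needs a surface of weight $2^{\mathrm{poly}(t)}$ and small genus that reveals the fibration, and we do not know how to find one there.

Section~\ref{sec:U} makes normal surfaces simplicial. Section~\ref{sec:sphere} treats the 3-sphere, and section~\ref{sec:bundles} treats solid tori and $S^1$-bundles. The last two sections assemble the proof.

\section{PACHNER MOVES AND NORMAL SURFACES}\label{sec:U}

Let $T$ be a triangulation of $M$ with $t$ tetrahedra. Let $F$ be a normal surface, or an almost normal surface with one octagon. It may be disconnected, bounded or one-sided. Let $b$ be the rank of $H_*(F;\ZZ_2)$. In this section $n=t+b+\log w(F)$, where $w(F)$ is the weight.

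\begin{thm}\label{thm:U}
There is a homeomorphism $h$ of $M$ such that $h(F)$ is normal or almost normal with the same disc types as $F$, and $T$ is close to a triangulation containing $h(F)$ as a subcomplex.
\end{thm}

\subsection{TREES AND COTREES}\label{ss:trees}

The triangulation divides $F$ into vertices, arcs and discs. A \emph{band} is a set of consecutive parallel arcs in a triangle of $T$ such that the adjacent discs on each side all have one type. The arcs of $F$ fall into $O(t)$ bands.

\begin{lem}\label{lem:trees}
The arcs of $F$ can be divided into a small number of bands of three kinds. In each component of $F$ the \emph{tree} arcs form a spanning tree, and the \emph{cotree} arcs are interior and dual to a spanning tree of the dual graph. At most $b$ arcs remain, and we call them \emph{loose}.
\end{lem}

\begin{proof}
Let $\Gamma$ be the dual graph of $F$, or a subgraph of its 1-skeleton, whose edges form $k$ bands. Order the edges band by band, and consecutively within each band. An edge is \emph{redundant} if earlier edges join its ends. The other edges form a spanning forest. We claim that it is a union of a small number of bands.

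Let $\hat\Gamma$ be the double cover whose cells are cells of $\Gamma$ with a transverse direction. Stepping to the next sheet in that direction defines an injection $\sigma$ on all edges of $\hat\Gamma$ except $2k$ at the ends of the bands. It commutes with the boundary operator. In a band $e_1,\dots,e_m$ let $\hat e_i$ be the lift pointing towards larger indices. Call $i$ \emph{closing} if $\hat e_i$ lies in a mod 2 cycle $z_i$ whose other edges are lifts of edges earlier than $e_i$.

If $i$ is closing, then $e_i$ is redundant. Any other redundant edge creates the first one-sided cycle in its component of the graph built so far. These cycles are disjoint, so there are at most $b$ such edges.

Suppose that more than $2k$ closing indices $i<m$ are followed by an index that is not closing. Then some non-empty sum $z$ of the corresponding cycles $z_i$ avoids the $2k$ exceptional edges. If $i$ is the largest index in the sum, then the cycle $\sigma z$ shows that $i+1$ is closing. This contradiction proves the claim.

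Apply the claim to the dual graph to get the cotree arcs. The other arcs form a connected graph in each component of $F$, and a second application gives the tree arcs. A component $F_0$ is left with $2-\chi(F_0)$ arcs.
\end{proof}

Make each loose arc a band by itself. In each component of $F$ choose one vertex and one disc as \emph{roots}, and make an arc of each root a band by itself. A vertex or disc is \emph{singular} if it is incident to the first or last arc of a band. The number of singular cells is small. A non-singular cell has on each side a parallel neighbour whose arcs lie in the same bands as its own. This neighbour is not a root and has no loose arcs.

Let $A$ be a thin regular neighbourhood of the union of the 1-skeleton of $T$ and the strips spanned by the tree bands. Let $B$ be the closure of $M-A$ and put $\Sigma=\partial A$. Let $E_A$ consist of one disc across each tree band, and the discs separating the neighbourhoods of the vertices of $T$ from those of the edges. Let $E_B$ be the intersection of $B$ with the 2-skeleton of $T$. Then $G=\partial E_A\cup\partial E_B$ is a small cellular graph in $\Sigma$. Put $c=F\cap\Sigma$.

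From now on $H$ stands for $A$ or $B$. The discs $E_H$ cut $H$ into balls. We call the arcs of $F\cap E_H$ \emph{chords}. They cut $F\cap H$ into \emph{polygons}. In $A$ the polygons correspond to vertices of $F$ and the chords to tree arcs. In $B$ the polygons correspond to discs, and the chords to cotree and loose arcs. In both cases the polygons and the non-loose chords form a rooted forest. So $F\cap H$, cut along its loose chords, is a union of discs.

\subsection{REMOVING SPIRALS}\label{ss:spirals}

A component of $\Sigma-(G\cup c)$ is a \emph{rectangle} if it lies between two parallel arcs of $c$ which belong only to non-singular polygons. The other components are \emph{singular regions}, and their total number of sides is small. Make each rectangle a unit square, with $c$ horizontal and $G$ vertical. Let $\Sigma^\flat$ be the interior of the union of the closed rectangles. This flat surface has a small number of components and small $|\chi|$. Each component lies in $\partial M$ or in $A\cap B$, because $c$ passes from one to the other only at loose arcs.

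A \emph{cylinder} is a maximal open annulus in $\Sigma^\flat$ foliated by closed geodesics that are neither horizontal nor vertical. It is a \emph{$d$-cylinder} if these cross $c$ in $d$ points. A strand of $c$ then spirals through it, advancing $d$ units vertically in each \emph{turn}. The number of turns $q(C)$ of a $d$-cylinder $C$ is its vertical height divided by $d$. The cylinder is left- or right-handed according to the side to which the strands advance, which does not depend on their orientation. Its \emph{middle} is obtained by removing one turn at each end.

\begin{lem}\label{lem:middles}
For fixed $d$ the middles of the $d$-cylinders are disjoint, and the number of non-empty ones is small.
\end{lem}

\begin{proof}
Let $z$ lie in two middles. The vertical segment of radius $d$ about $z$ lies in both cylinders. The first return of a horizontal ray from $z$ to this segment determines the closed geodesic through $z$ in either cylinder, so the cylinders coincide. Hence the cores are disjoint. They are essential and pairwise non-parallel in $\Sigma^\flat$, which bounds their number.
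\end{proof}

A \emph{tube} is a solid torus $S^1\times[0,1]\times[0,L]$ in $H$, swept out by parallel non-singular polygons, with the following properties. The last factor is the vertical direction. The \emph{sides} $S^1\times\{0,1\}\times[0,L]$ are subannuli of the middles of two $d$-cylinders. The surface $F$ meets the tube in the product of $[0,1]$ with a family of helices. The two sides then have equally many turns and opposite handedness.

Every polygon in a tube touches a side, so tubes with disjoint sides are disjoint. Two tubes with the same $d$ that overlap away from their end turns share a chord running from one side to the other, so both pairs of their sides overlap. Thus tubes with disjoint left-handed sides, or with disjoint right-handed sides, become disjoint when a few turns are trimmed from each.

\begin{lem}\label{lem:tubes}
Let $C$ be a $d$-cylinder in $\partial H$. All but a small number of its turns are covered by sides of a small number of disjoint tubes in $H$.
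\end{lem}

\begin{proof}
We freely discard a bounded number of turns at the ends of $C$. Let $\gamma$ be a strand of $c$ running through $C$. The chords of $H$ with both ends on $\gamma$ do not cross, and a vertical shift by $d$ moves such a chord one turn along $\gamma$. So each of them spans less than a turn, since otherwise it would meet its translate. If all the chords meeting $\gamma$ were of this kind, then $\gamma$ would return after one turn to some polygon it started from. But it reaches the $d$th neighbour of that polygon.

Hence there are consecutive parallel chords $e_0,\dots,e_L$ as follows. Their near ends $x_0,\dots,x_L$ fill a cross-section $J$ of $C$. Their far ends $y_0,\dots,y_L$ fill a vertical interval $J'$, and $y_m$ does not lie on the strand of $C$ through $x_m$. So $e_m,e_{m+d},e_{m+2d},\dots$ are nested in a disc of $F\cap H$. Let $K_m$ be the subdisc between $e_m$ and $e_{m+d}$. Its \emph{near side} is a turn of $C$ from $x_m$ to $x_{m+d}$. Its \emph{far side} runs from $y_m$ to $y_{m+d}$. When we travel around $\partial K_m$, the two sides advance in opposite vertical directions. They therefore have opposite handedness.

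Follow the far sides from $J'$ until they first return to $J'$ or meet a singular polygon. These arcs overlap at most in pairs, so few of them meet singular polygons. It follows that $J'$ can be cut at a small number of points so that, on each resulting interval of more than one point, the arcs run parallel through rectangles until they return.

\smallskip\noindent\textbf{Claim.} If $y_m$ and $y_{m+d}$ lie in one interval, the arc from $y_m$ first returns at $y_{m+d}$.

\smallskip
Otherwise it returns at a point $y_j$ inside the far side of $K_m$. The parallel arc from $y_{m+d}$ returns at a point $y_{j'}$ on the far side of $K_{m+d}$, where $|j-j'|=d$. So $e_{m+d}$ separates $e_j$ from $e_{j'}$, and the turn from $x_j$ to $x_{j'}$ contains an end of $e_{m+d}$ in its interior. A turn meets $J$ only at its ends, so this point is $y_{m+d}$. Thus $y_{m+d}\in C$, and a turn of $C$ joins it to $y_m$. This turn cannot properly contain the near side of $K_m$, so it is the far side of $K_m$. But that side has the wrong handedness. The claim follows.

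On each long interval the far sides therefore sweep out part of a $d$-cylinder. Every polygon of $K_m$ touches one of its two sides, so it is non-singular, and $K_{m+1}$ is parallel to $K_m$. The region swept out by these discs is a tube once a few turns are trimmed from its ends. We lose a bounded number of turns for each interval.
\end{proof}

\begin{prop}\label{prop:spirals}
After replacing $F$ by a homeomorphic image $h(F)$, with the same bands and no greater weight, every cylinder has a small number of turns.
\end{prop}

\begin{proof}
Consider the homeomorphisms $h$ that preserve $A$, $B$ and the loose chords, and for which $h(F)$ is carried by the same bands with the same singular cells. Choose $h(F)$ of least weight, call it $F$, and fix $d$.

Form a graph whose vertices are the $d$-cylinders with non-empty middles, say $n_0$ of them, and whose edges are the tubes with at least three turns. Direct tubes in $A$ from their left-handed to their right-handed side, and tubes in $B$ the other way. A cylinder in $\partial M$ meets only $A$, so it is a source or a sink. By lemma~\ref{lem:tubes} there is a small number $k$ such that every cylinder $C$, other than such a sink, has outgoing tubes with at least $q(C)-k$ turns in total. After trimming, all the tubes chosen in each handlebody are disjoint. So those entering $C$ have at most $q(C)$ turns in total.

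Suppose that $q(C_0)>kn_0$. If no directed cycle and no sink in $\partial M$ can be reached from $C_0$, add these inequalities over the cylinders that can be reached. This gives $q(C_0)\le kn_0$, a contradiction. The same argument applies with the directions reversed. So there is a directed cycle, or a directed path from $\partial M$ to $\partial M$. We may assume that it visits each cylinder once. Its tubes lie alternately in $A$ and $B$, and those in one handlebody are disjoint.

In each of these tubes perform the twist along $S^1\times[0,1]$ which unwinds the helices by one turn. The image of $F$ is still transverse to the vertical intervals, and meets each of them in $d$ fewer points. Every cylinder of the cycle or path that lies in $A\cap B$ is unwound once from each side. So the homeomorphisms of $A$ and $B$ agree there up to isotopy, and the two images of $F$ match after a vertical isotopy. We obtain a homeomorphic image of $F$ with the same bands and smaller weight. This is a contradiction.
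\end{proof}

We assume from now on that $F$ is as in proposition~\ref{prop:spirals}.

\subsection{TRACING A CURVE}\label{ss:trace}

Let $X$ be a union of arcs of $c$ with ends on $G$. It cuts the edges of $G$ into \emph{$X$-segments}.

\begin{lem}\label{lem:phrases}
Every oriented arc $\gamma\subset c$ can be divided into a small number of consecutive \emph{phrases} so that each phrase meets each $X$-segment at most twice, where $X$ is the union of the earlier phrases.
\end{lem}

\begin{proof}
Let $z_0,z_1,\dots$ be the points of $\gamma\cap G$ in order. At time $i$ call $z_0,\dots,z_{i-1}$ \emph{old}. Measure distance along an edge of $G$ by counting points of $c$. Declare the two regions next to the arc of $c$ preceding $z_0$ to be singular.

If the edge through $z_i$ contains no old point, make $z_i$ a phrase. This happens at most once for each edge. Otherwise start a \emph{run}, and let the \emph{companion} of $z_i$ be the nearest old point, at distance $d$ say. Move $z_i$ and its companion along $c$ in parallel. While the strip between them consists of rectangles, the companion stays the nearest old point on its side. End the run when
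\begin{enumerate}
\item[(i)] the strip runs into a singular region, or
\item[(ii)] an old point on the other side comes closer than $d/2$.
\end{enumerate}

For each vertical side $g$ of a singular region, and each direction along its edge, record the distance from $g$ to the nearest old point. In case (i) some $g$ lies between $z_i$ and its companion. Then $z_i$ lowers one record from at least $a+d/2$ to some $a\le d$, and so to at most two thirds of its value. Hence (i) occurs a small number of times. After (ii) the next run starts with less than half the previous value of $d$. So the number of runs is small.

If the companion moves backwards along $\gamma$, all companions precede the run. Each point of the run then lies in an $X$-segment that ends at its companion. Distinct points have distinct companions, so the run is a phrase. If the companion moves forwards, $p$ steps behind, cut the run into blocks of $p$ points. Each block is a phrase for the same reason. If there are $m>3$ blocks, the strip contains a flat annulus, which lies in a cylinder with at least $m-3$ turns. So $m$ is small.
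\end{proof}

Let $X\subset X'$ both have a small number of components. We call $X'$ a \emph{short extension} of $X$ if $X'-X$ meets every $X$-segment in a small number of points. In that case $X'\cup X''$ is a short extension of $X\cup X''$ for every $X''$ with a small number of components.

For a polygon $P$ of $H$, let $D(P)$ be the union of $P$ and its descendants in the forest. Let $|P|$ be the number of polygons in $D(P)$.

\begin{lem}\label{lem:growth}
There is a small sequence $\emptyset=U_0\subset\dots\subset U_N=F\cap H$ such that each $U_i$ is a union of a small number of sets $D(P)$, and $U_{i+1}\cap\Sigma$ is a short extension of $U_i\cap\Sigma$.
\end{lem}

\begin{proof}
Call $P$ \emph{marked} if $D(P)$ contains a singular polygon. The marked polygons form a forest with a small number of leaves. Let $U(m)$ be the union of the sets $D(P)$ with $P$ marked and $|P|\le m$. The maximal such $P$ are pairwise incomparable, so their number is small.

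We first show that the step from $U(m-1)$ to $U(m)$ is short. It adds a small number of marked polygons, each with a small number of sides, together with the sets $D(R)$ for their unmarked children $R$. All the polygons in $D(R)$ are non-singular. So the neighbour $R_1$ of $R$ on either side has $D(R_1)$ parallel to $D(R)$, and $|R_1|=|R|$. Continuing on each side, we reach marked polygons $R'$ and $R''$ with $|R'|=|R''|<m$. The parallel discs from $D(R')$ to $D(R'')$ have equal size, so they are disjoint, and the outer two lie in $U(m-1)$. Therefore $D(R)$ meets each segment determined by $U(m-1)$ at most once.

Next divide the marked forest into a small number of paths $P_1,\dots,P_k$ in which, for $j>1$, the polygon $P_j$ is non-singular and has $P_{j-1}$ as its only marked child. Along such a path $D(P_j)\cap\Sigma$ grows by the extension of two arcs of $c$. Apply lemma~\ref{lem:phrases} to both arcs. Call $m$ \emph{critical} if, for some path, $m=|P_1|$, or $m=|P_j|$ and the first point of a phrase is added with $P_j$.

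Take for the $U_i$ the sets $U(m-1)$ and $U(m)$ with $m$ critical. A step that passes no critical value adds a small number of arcs. Each of them lies in one phrase whose predecessors are already present, so this step is short as well.
\end{proof}

\subsection{GROWING THE SURFACE}

We attach small scaffolds to the sets just constructed. Let $X\subset c$ have a small number of components. An \emph{$X$-graph} is a cellular graph consisting of $X$ and a small number of $X$-segments, including those at the vertices of $G$ and at the ends of $X$. To get one, start with $G\cup X$ and delete other segments for as long as they separate distinct faces. Each point of $X\cap G$ adds a segment and each arc of $X-G$ adds a face, so few segments survive. If $X'$ is a short extension of $X$, the union of an $X$-graph and an $X'$-graph is small.

Now let $U$ be one of the sets $U_i$. Its chords cut $E_H$ into \emph{$U$-pieces}, each with a small number of sides. The union $U\cup E_H$ cuts $H$ into balls. Keep the pieces that lie in $\partial M$, or are adjacent to a loose chord of $U$ or to a chord in the frontier of $U$. Delete other pieces for as long as they separate distinct balls. Each polygon of $U$ adds a ball and each chord adds a piece, and these two numbers differ by a small amount. So few pieces survive. Together with $U$ and $\partial H$ they form a small scaffold $Z_H(U)$. It meets $\Sigma$ in $U\cap\Sigma$ and a small number of $(U\cap\Sigma)$-segments.

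If $U\subset U'$ are consecutive, we can pass from $Z_H(U)$ to $Z_H(U')$ as follows. Add the $U$-pieces that contain a piece of $Z_H(U')$. Since the extension is short, each $U$-piece contains a small number of chords of $U'$. So the pieces now present cut $U'-U$ into a small number of discs, which are properly embedded in the rooms. Add these discs, and then delete the pieces that do not belong to $Z_H(U')$. Every step is of type (c) in lemma~\ref{lem:moves}.

\begin{proof}[Proof of theorem~\ref{thm:U}]
Add $\Sigma$ and $E_A$ to the 2-skeleton of $T$, one disc at a time. Then erase the part of the 2-skeleton inside each ball of $A-E_A$, where it is a cone. This shows that $T$ is close to $Z_A(\emptyset)\cup Z_B(\emptyset)$. Insert a layer with graph $G$ along $\Sigma$.

Let $X_0,\dots,X_N$ and $Y_0,\dots,Y_{N'}$ be the intersections with $\Sigma$ of the sequences from lemma~\ref{lem:growth}, for $A$ and $B$ respectively. Choose an $(X_i\cup Y_j)$-graph $G_{ij}$ for each $i$ and $j$, with $G_{00}=G$. Any bounded number of these graphs with nearby indices have a small union.

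For $i=0,1,\dots$, insert the layer $G_{i+1,0}$ next to $A$ and pass from $Z_A(U_i)$ to $Z_A(U_{i+1})$. Then do the same for $B$, with the layers $G_{0,j+1}$. Read from $A$ to $B$, the stack now follows the lattice path
\[(N,0)\longrightarrow(0,0)\longrightarrow(0,N').\]
Push this path across the grid, one square at a time, by replacing single layers. After $NN'$ replacements it becomes
\[(N,0)\longrightarrow(N,N')\longrightarrow(0,N').\]

The set $Y_{N'}$ contains every point of $c\cap\partial E_B$. So every graph on the second leg has a small union with the part of $Z_B(F\cap B)$ in $\Sigma$, and we may delete these layers one at a time, starting next to $B$. Every graph on the first leg contains $X_N=c$, so their union is small and we may merge them into one layer. The resulting scaffold contains $F\cap A$, $c\times I$ and $F\cap B$, whose union is isotopic to $F$.
\end{proof}

We record what this gives when $M$ is closed. After removing the last layer, the final scaffold consists of $\Sigma$, $F$ and a small number of the pieces into which $F$ cuts $E_A$ and $E_B$. We may add any small number of further pieces.

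\section{TRIANGULATIONS OF THE 3-SPHERE}\label{sec:sphere}

Let $T$ triangulate a closed manifold. Form $T^\circ$ by replacing one tetrahedron with a fixed triangulation of a tetrahedron from which a smaller one has been removed. Let $T_1\#T_2$ be the result of gluing $T_1^\circ$ to $T_2^\circ$.

\begin{lem}\label{lem:holes}
Up to homeomorphism, the following hold.
\begin{enumerate}
\item[(a)] The hole in $T^\circ$ can be moved to any other tetrahedron by linearly many interior moves.
\item[(b)] A Pachner move on $T$ is realized by a bounded number of interior moves on $T^\circ$.
\item[(c)] If a simplicial sphere $S$ divides $T$ into $K_1$ and $K_2$, then $T$ is close to $T_1\#T_2$, where $T_i$ is $K_i$ with its boundary coned off.
\end{enumerate}
\end{lem}

\begin{proof}
Moving the hole across a face, or performing a move on a ball that contains the hole, is one of finitely many pictures. This gives (a) and (b). For (c), let $\tau$ be a triangle of $S$ and put $D=S-\operatorname{int}\tau$. Open $T$ up along $D$ and insert a single room, using lemma~\ref{lem:moves}. The cone on its boundary consists of two copies of $v*D$, glued along $v*\partial\tau$. Adding one copy to each $K_i$ gives $T_i$ with the tetrahedron $v*\tau$ removed.
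\end{proof}

For a triangulation $T$ of $S^3$, let $\kappa(T)$ be the least number of interior moves that turn $T^\circ$ into one tetrahedron, maximized over the positions of the hole. By lemma~\ref{lem:holes}, close triangulations have values of $\kappa$ that differ by a small amount. Moreover
\begin{equation}\label{eq:sum}
\kappa(T_1\#T_2)\le\kappa(T_1)+\kappa(T_2)+\text{a small number}.
\end{equation}
To see this, move the new hole into $T_1$, simplify $T_2^\circ$, and then simplify what is left.

A \emph{diagram} is a Heegaard surface of $S^3$ with transverse multicurves $\alpha$ and $\beta$ that bound discs on its two sides. We require each multicurve to cut the surface into planar pieces. The surface and the discs form a scaffold once $\alpha\cup\beta$ is extended to a small cellular graph. A homeomorphism of the surface that fixes $\alpha\cup\beta$ extends to $S^3$. So, by proposition~\ref{prop:mstw}, $\kappa$ is defined for a diagram up to a small error. Adding, deleting or sliding a curve changes it by a small amount. A triangulation has a diagram, close to it, with an $\alpha$-curve for each edge and a $\beta$-curve for each triangle.

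The \emph{length} of a $\beta$-curve is its number of crossings with $\alpha$. A \emph{region} is a component of the surface cut along $\beta$.

\begin{lem}\label{lem:crush}
Suppose that every $\beta$-curve of a diagram has length at most three. Suppose that each region has at most four boundary curves of length three, and that at most $k$ regions have more than two. Then there are triangulations $T_i$ of $S^3$, with at most $k$ tetrahedra in total, such that $\kappa$ of the diagram is at most $\sum\kappa(T_i)$ plus a small number.
\end{lem}

\begin{proof}
Apply the first available operation from the following list, repeatedly. None of them violates the hypotheses or increases the total value of $k$.

(1) A curve of one family that misses the other family gives a separating sphere. Cut along it and cap off, obtaining two diagrams, and use lemma~\ref{lem:holes}(c) and (\ref{eq:sum}).

(2) Suppose that a curve $\beta_0$ has length one, or has length two and meets distinct $\alpha$-curves. Let $\alpha_0$ be a curve that it meets. Slide the other $\beta$-curves off $\alpha_0$ over $\beta_0$, and cancel the pair. No other length increases, and each region keeps its other boundary curves.

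(3) Suppose that $\beta_0$ has length two and meets one curve $\alpha_0$ twice. The crossings have opposite signs, since otherwise $\beta_0$ would bound a M\"obius band on one side and a disc on the other, giving a projective plane in $S^3$. Surger $\alpha_0$ along an arc of $\beta_0$. This leaves the other lengths unchanged and makes (1) apply to $\beta_0$.

If none of these applies, all lengths are three. Shrinking the boundary curves of a region to points turns its $\alpha$-arcs into a trivalent graph on a sphere, with at most four vertices.

(4) If this graph can be disconnected by removing at most two edges, some curve in the region meets $\alpha$ at most twice and has boundary curves on both sides. Add it to $\beta$ and eliminate it by (1), (2) or (3).

(5) If the graph is a theta graph and its two vertices come from distinct $\beta$-curves, delete one of these curves. This merges the region with a neighbour, whose number of boundary curves does not change.

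The number of curves of length three never increases, and (5) decreases it. While it stays constant, each use of (4) increases the number of regions adjacent to such curves. The other operations remove curves. So the process ends after a small number of steps, and all the diagrams remain small.

At the end, a diagram with no curves or with a theta graph has bounded size. In every other diagram all the graphs are complete graphs on four vertices. Such a diagram comes from a triangulation with one tetrahedron for each region.
\end{proof}

\begin{thm}\label{thm:sphere}
For every triangulation $T$ of $S^3$ with $t$ tetrahedra, $\kappa(T)$ is bounded by a polynomial in $t$. In particular, any two triangulations of $S^3$ are close.
\end{thm}

\begin{proof}
We reduce $T$ to diagrams as in lemma~\ref{lem:crush} whose values of $k$ add up to less than $t$. If $T$ has more than one vertex, delete from its diagram the $\alpha$-curve of an edge joining distinct vertices. A tetrahedron containing this edge retains at most two faces of length three.

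Otherwise write the sphere from proposition~\ref{prop:known}(d) as a sum of fundamental surfaces. One summand has positive Euler characteristic, so it is a sphere $F$. It is not the vertex link, which is not a summand of any other connected surface. So $F$ contains a quadrilateral or an octagon, and has weight $2^{O(t)}$. Apply theorem~\ref{thm:U}, and rename $h(F)$ as $F$.

The surface $F$ cuts each triangle of $T$ into one central part, with three sides on edges of $T$, and other parts with two such sides. In the final scaffold, include all the pieces of $E_B$ on the boundary of any component of $B-(E_B\cup F)$ that meets a central part. A tetrahedron contains one such component, meeting four central parts, unless it contains a quadrilateral or an octagon. In that case it contains two, each meeting two central parts.

Split the scaffold along $F$ by lemma~\ref{lem:holes}(c). Let $X$ be one side of $F$. Its capped-off sphere has a Heegaard splitting into $B\cap X$ and the union of $A\cap X$ with the cap. Let $\beta$ consist of the boundaries of the chosen pieces of $E_B$ in $X$.

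To define $\alpha$, take a disc of $A$ across each interval into which $F$ cuts an edge of $T$. Join these discs by strips running midway between consecutive arcs of the tree bands. The tree arcs contain no cycle, so the result is again a family of discs. It cuts $A$ into a neighbourhood of $F\cap A$ and a neighbourhood of the vertex. As $A$ has small genus, the number of discs is small. Let $\alpha$ consist of the boundaries of those in $X$.

These discs meet each piece of $E_A$, and each $c$-segment, at most once. So we can add them to the scaffold, and then remove $F\cap A$ and the pieces of $E_A$, by lemma~\ref{lem:moves}(c). We arrive at the diagram $(\alpha,\beta)$. The length of a $\beta$-curve is the number of sides of its piece that lie on edges of $T$. So lemma~\ref{lem:crush} applies to the two sides, with values of $k$ that add up to less than $t$.

Let $f(t)$ be the maximum of $\kappa$ over triangulations with at most $t$ tetrahedra. We have shown that, for some polynomial $\pi$ with non-negative coefficients,
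\[f(t)\le\pi(t)+\max\Bigl\{\sum f(t_i):\sum t_i<t\Bigr\}.\]
Induction gives $f(t)\le t\,\pi(t)$.
\end{proof}

\begin{thm}\label{thm:rooms}
A triangulation of any 3-manifold is close to every scaffold that it contains as a subcomplex. Hence two scaffolds are close if they are subcomplexes of one small triangulation.
\end{thm}

\begin{proof}
After subdividing, let $K$ be a room with simplicial boundary. Choose a triangle $\tau\subset\partial K$ and put $D=\partial K-\operatorname{int}\tau$. Insert two copies of $v*D$ along $D$, as in lemma~\ref{lem:holes}(c). The union of $K$ and the inner copy is a triangulated 3-sphere with a tetrahedron removed. By theorem~\ref{thm:sphere}, a small number of interior moves turn it into $v*\tau$. Together with the outer copy this is the cone on $\partial K$. The homeomorphism involved is fixed on the boundary of a ball, so it is isotopic to the identity.
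\end{proof}

\section{TRIANGULATIONS OF SOLID TORI AND $S^1$-BUNDLES}\label{sec:bundles}

We shall apply our results to pieces of a manifold, whose boundary triangulations we are not free to change. The next lemma allows this.

\begin{lem}\label{lem:collar}
Let $N$ be a submanifold of $M$ which is a subcomplex, or a component of $M$ cut along a simplicial surface. Any small sequence of moves on $N$ can be carried out within $M$ by a small number of moves, at the price of inserting a small stack along $\partial N$.
\end{lem}

\begin{proof}
When a move changes the triangulation of $\partial N$ from $\tau$ to $\tau'$, insert the layers $\tau,\tau',\tau$ and assign the inner two to $N$. By theorem~\ref{thm:rooms}, this is close to performing the move on $N$.
\end{proof}

A \emph{Farey triangulation} of a torus has two triangles and one vertex. Their isotopy classes are the vertices of a tree whose edges are diagonal flips. Those containing a given slope form a line, and two such lines share at most one edge. Every small cellular graph on a torus is \emph{near} a Farey triangulation, meaning that their union is small. To find one, take the two loops left over by a tree and a cotree, and add a diagonal.

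\begin{lem}\label{lem:farey}
Up to homeomorphisms fixed on the boundary, the following hold.
\begin{enumerate}
\item[(a)] Two stacks on $T^2\times I$ that agree on the boundary are close.
\item[(b)] Two triangulations of a solid torus that agree on the boundary are close. A Farey triangulation near the boundary lies at small distance from the line of the meridian.
\end{enumerate}
Both statements remain valid for pieces of a larger triangulation.
\end{lem}

\begin{proof}
(a) Insert a near Farey layer beside each layer, and delete the original layers except at the ends. Consecutive Farey layers have a small union. Isotope them into minimal position, with a common vertex, by moving across one bigon or edge at a time. Their distance in the tree is small, and we interpolate the flips along the geodesic between them. Each step takes place within a small common refinement.

The stack now follows a path in the tree. A backtrack $\varphi,\varphi',\varphi$ is removed by deleting its middle layer, so the path can be made geodesic. A Farey triangulation has no non-trivial automorphism isotopic to the identity. So the resulting stack is determined by its ends.

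(b) Use proposition~\ref{prop:known}(b), theorem~\ref{thm:U} and lemma~\ref{lem:collar} to make a meridian disc simplicial inside a small stack. By theorem~\ref{thm:rooms}, the inner part can be replaced by the scaffold consisting of a Farey triangulation and a meridian disc attached to one of its edges. Make the stack geodesic by (a). Absorb the innermost flips for as long as they keep the meridian, again by theorem~\ref{thm:rooms}. What remains is the shortest path from the boundary to the line of the meridian. It is small and depends only on the boundary.
\end{proof}

\noindent\textbf{Definition.} Fix a Seifert fibration of $M$ and a non-empty finite set of fibres that includes the singular ones. Remove solid torus neighbourhoods of these fibres and a collar of $\partial M$. This leaves an $S^1$-bundle $M_0\to S$. A triangulation is \emph{standard} if it is a stack on the collar and is given on $M_0$ by a scaffold consisting of $\partial M_0$, a section, and the vertical annuli over arcs that cut $S$ into discs. There is no condition on the solid tori.

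\begin{prop}\label{prop:exist}
Let $M$ be Seifert fibred, with non-empty boundary, and not a solid torus. Every triangulation of $M$ is close to one that has the same boundary and is standard for some fibration. The chosen fibres are the singular ones, or one regular fibre if there are none.
\end{prop}

\begin{proof}
Take the annuli from proposition~\ref{prop:known}(e). They are vertical in some fibration. Discard an annulus whenever it separates two distinct solid tori, one of which contains no singular fibre. Afterwards there is only one solid torus, or each contains exactly one singular fibre. The number of singular fibres and the Euler characteristic of the base are $O(t)$ \cite{Mi2}, so a small number of annuli remain.

By theorem~\ref{thm:U} and lemma~\ref{lem:collar}, a homeomorphic image of these annuli becomes simplicial inside a small stack. Use the corresponding image of the fibration. The annuli and the inner boundary of the stack form an $S^1$-bundle $\Lambda$ over a graph. Choose a vertex on each of its branch circles, and join these vertices by an edge path across each annulus of $\Lambda$. This gives a section of $\Lambda$.

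Let $M_0$ be a regular neighbourhood of $\Lambda$. After a bounded number of barycentric subdivisions, the section extends to a simplicial section of $M_0$. We also get simplicial vertical annuli in $M_0$, dual to the edges of the graph. Now apply theorem~\ref{thm:rooms}.
\end{proof}

\begin{prop}\label{prop:unique}
Let $P$ and $Q$ be standard for the same fibration and the same chosen fibres, and suppose that they agree on $Y$. Then they are close, up to a homeomorphism which preserves each boundary component and is isotopic to the identity on $Y$.
\end{prop}

\begin{proof}
Remove the stacks along $\partial M-Y$ by boundary moves, and call the corresponding tori of $\partial M_0$ \emph{free}. On each torus $R_i$ of $\partial M_0$, the slopes of the two sections differ by $k_i$ fibres. With the signs given by the orientation of $M_0$, we have $\sum k_i=0$. A twist along a vertical annulus from $R_i$ to $R_j$ changes $k_i$ and $k_j$ by opposite units.

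We claim that $|k_i|$ is small if $R_i$ is not free. For each of $P$ and $Q$, take a Farey triangulation of $R_i$ containing the fibre and the slope of the section. These two lie on the line of the fibre, at distance $|k_i|+O(1)$. If $R_i$ is parallel to a component of $Y$, both are at small distance from a Farey triangulation near that component. If $R_i$ bounds a solid torus, both are at small distance from the line of the meridian, by lemma~\ref{lem:farey}(b). This line projects to at most one edge of the line of the fibre. The claim follows in both cases.

Twist $Q$ along vertical annuli between free tori so that $k_i=0$ on all free tori but one. Then every $|k_i|$ is small. Now change the section of $P$ by a small number of twists along annuli over simple edge paths, so that all the $k_i$ vanish. The old and new scaffolds have a small common refinement, so they are close by theorem~\ref{thm:rooms}.

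Two sections with isotopic boundaries differ by vertical twists whose composition is isotopic to the identity on $\partial M_0$ (compare \cite[lemma 6.1]{Mi2}). So we may assume that the sections coincide. By proposition~\ref{prop:mstw}, a homeomorphism of $S$ fixed on $\partial S$ makes the two systems of arcs cross a small number of times. It lifts to a homeomorphism of $M_0$ which preserves the section and is fixed on $\partial M_0$.

The two scaffolds on $M_0$ now have a small common refinement. By theorem~\ref{thm:rooms} and lemma~\ref{lem:collar} we can make $P$ and $Q$ agree on $M_0$. Lemma~\ref{lem:farey} then makes them agree on the solid tori and on the collar of $Y$.
\end{proof}

\section{EXCEPTIONAL MANIFOLDS}\label{sec:exceptional}

We now prove theorem~\ref{thm:main} for the three manifolds with boundary whose fibrations are not unique up to isotopy, and for the closed manifolds without essential vertical tori.

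\smallskip\noindent\textbf{The solid torus.} If $Y=\partial M$, use lemma~\ref{lem:farey}(b). If $Y$ is empty, remove the stack constructed in its proof by boundary moves.

\smallskip\noindent\textbf{The manifolds $T^2\times I$ and $\KI$.} Each has at most two fibrations up to homeomorphism. So propositions~\ref{prop:exist} and~\ref{prop:unique}, with $Y=\emptyset$, show that every triangulation is close to a homeomorphic image of one fixed triangulation. For $T^2\times I$ we take a product. For $\KI$ we take a triangulation $K_0$ whose 1-skeleton contains regular fibres of both fibrations.

If we keep the boundary fixed, lemma~\ref{lem:collar} shows that every triangulation of $T^2\times I$ is close to a stack. Likewise every triangulation of $\KI$ is close to $K_0$ with a stack attached. Here the homeomorphism can be dropped at bounded cost, because the mapping class group of $\KI$ is finite. Now remove layers at the boundary components outside $Y$, and apply lemma~\ref{lem:farey}(a).

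\smallskip\noindent\textbf{The manifolds $S^3$ and $\RP^3$.} The first is theorem~\ref{thm:sphere}. In $\RP^3$ a projective plane of least weight is fundamental, by proposition~\ref{prop:known}(c). Theorem~\ref{thm:U} makes a projective plane simplicial, and it is then a scaffold. Theorem~\ref{thm:rooms} and proposition~\ref{prop:mstw} finish the proof.

\smallskip\noindent\textbf{Prism manifolds.} These include the lens spaces that contain a Klein bottle. Take a Klein bottle of least weight. It is incompressible, and we may assume that it is normal. If it were a sum, all components of the summands would have zero Euler characteristic, by proposition~\ref{prop:known}(c). One of them would be non-zero in $H_2(M;\ZZ_2)$, hence one-sided, and so would be a lighter Klein bottle. Therefore it is fundamental, and theorem~\ref{thm:U} makes a Klein bottle simplicial.

Replace its neighbourhood by $K_0$. The complement is a solid torus. By the classification of prism manifolds, $M$ determines its meridian up to the finitely many mapping classes of $\KI$. Apply lemma~\ref{lem:farey}(b).

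\smallskip\noindent\textbf{The other lens spaces and $S^2\times S^1$.} We first make a Heegaard torus simplicial. For lens spaces this is proposition~\ref{prop:known}(f). In $S^2\times S^1$ make an essential sphere simplicial, and take a simplicial loop that crosses it once. By the light bulb trick this loop is the core of a Heegaard solid torus.

Treat both solid tori as in lemma~\ref{lem:farey}(b), and cancel backtracks. What remains is a shortest path between the lines of the two meridians. The Heegaard torus is unique up to homeomorphism (see \cite{BO} for lens spaces), so the result depends only on $M$.

\smallskip\noindent\textbf{The manifold $\RP^3\#\RP^3$.} Make an essential sphere simplicial. By lemma~\ref{lem:holes}, the triangulation is close to a connected sum of two triangulations of $\RP^3$, and these can be simplified separately.

\section{CONCLUSION OF THE PROOF OF THEOREM \ref{thm:main}}

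Suppose that $M$ has boundary and is not one of the manifolds of section~\ref{sec:exceptional}. Its fibration is unique up to isotopy, so the theorem follows from propositions~\ref{prop:exist} and~\ref{prop:unique}.

It remains to treat a closed manifold $M$ with an essential vertical torus. We first show that every triangulation is close to one in which a regular fibre of some fibration is simplicial. By proposition~\ref{prop:known}(b) and theorem~\ref{thm:U}, we may assume that an essential torus $R$ is simplicial. It is vertical in some fibration. Indeed, it can be horizontal only in the three closed flat manifolds discussed in \cite[section 7]{Mi2}, and there every essential torus is vertical in some fibration. Cut $M$ along $R$, and use lemma~\ref{lem:collar} on the pieces.

If some piece is neither $T^2\times I$ nor $\KI$, its fibration is unique up to isotopy. Proposition~\ref{prop:exist} then makes a regular fibre simplicial. If some piece is $\KI$, replace it by $K_0$, which contains both possible fibres.

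Otherwise the only piece is $T^2\times I$, and we replace it by a stack. Then $M$ is triangulated by a cyclic sequence of Farey flips, in which we cancel all backtracks. The monodromy preserves the slope of the fibre. If it is $\pm\mathrm{id}$, no flips remain and every slope is a fibre of some fibration. If not, the remaining path runs along the axis of the monodromy, which is the line of the fibre. In both cases a regular fibre is simplicial.

Now drill out this fibre. The base orbifold of its exterior has negative Euler characteristic, so the exterior has a unique fibration up to isotopy. Proposition~\ref{prop:exist} makes the triangulation of the exterior standard. Counting the drilled fibre among the chosen ones, we obtain a standard triangulation of $M$.

Do this for both $P$ and $Q$. If the two fibrations are homeomorphic, proposition~\ref{prop:unique} completes the proof. Otherwise $M$ is the one flat manifold with two fibrations. Fix a standard triangulation for each of them. Proposition~\ref{prop:unique} connects $P$ and $Q$ to these, and a constant number of moves connects one to the other.

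In every case we have composed a bounded number of universal polynomial bounds. This proves theorem~\ref{thm:main}, and with it theorem~\ref{thm:intro}. \hfill$\Box$

\end{document}
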